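\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\D}{\Delta}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Mixed boundary conditions and arbitrary local data]{On Calder\'on type problems with mixed boundary conditions, bounded potentials and arbitrary local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
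We study the recovery of a magnetic potential, an electric potential and a Robin coefficient in a (degenerate) Schr\"odinger equation from measurements on an arbitrary open part of the boundary. For bounded measurable potentials in Lipschitz domains of any dimension $n\geq 2$ we prove that gauge invariance is the only obstruction to uniqueness, provided that the equation is non-degenerate near one measurement point. This removes the restrictions on the exponent, the dimension, the geometry and the magnetic potential from a theorem of Covi and R\"uland. We also obtain uniqueness in the local Calder\'on problem for Lipschitz conductivities. Both results follow from a unique continuation theorem for Green operators, which rests on a Carleman estimate for functions with values in the dual of a space of solutions.
\end{abstract}

\maketitle

\section{Introduction}

In impedance tomography one can often reach only a small part of the surface of a body, and the boundary condition on the rest is as unknown as the interior. Covi and R\"uland \cite{CR21} introduced a family of inverse problems for this situation. It couples a partial data Calder\'on problem to an inverse Robin problem, and it allows for conductivities which degenerate at the boundary like the weight in the Caffarelli--Silvestre extension. In this article we prove uniqueness for such problems with arbitrarily small measurement sets and merely bounded potentials.

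\subsection{The setting}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded, connected Lipschitz domain and let $d=\dist(\cdot,\p\Omega)$. Let $\Sigma_1,\Sigma_2\subset\p\Omega$ be disjoint and relatively open, with $\Sigma_2\neq\emptyset$. For
\begin{align}\label{eq:bounded}
A\in L^\infty(\Omega,\C^n),\quad V\in L^\infty(\Omega,\C),\quad q\in L^\infty(\Sigma_1,\C)
\end{align}
we consider the problem
\begin{align}\label{eq:mixed}
\begin{split}
-(\nabla+iA)\cdot w(\nabla+iA)u+wVu&=0 \mbox{ in }\Omega,\\
w\,\nu\cdot(\nabla+iA)u+qu&=0\mbox{ on }\Sigma_1,\\
u&=f\mbox{ on }\Sigma_2,\\
u&=0\mbox{ on }\p\Omega\setminus(\Sigma_1\cup\Sigma_2).
\end{split}
\end{align}
The weight $w$ is subject to two conditions:
\begin{itemize}
\item[(W1)] $w$ is locally Lipschitz in $\Omega$, and $C^{-1}d^{\alpha}\leq w\leq Cd^{-\alpha}$ for some $\alpha\in[0,1)$.
\item[(W2)] Near some point $p\in\Sigma_2$, $w$ is Lipschitz and bounded below by a positive constant.
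\end{itemize}
As in \cite{CR21}, we always assume that zero is not an eigenvalue of \eqref{eq:mixed}. The measurements are then given by the partial Dirichlet-to-Neumann map
\[
\Lambda_{w,A,V,q}:f\mapsto w\,\nu\cdot(\nabla+iA)u|_{\Sigma_2},
\]
whose weak definition is given in Section \ref{sec:well}.

\subsection{Two model weights}
The main examples are
\begin{itemize}
\item[(a)] $w=1$, with arbitrary $\Omega,\Sigma_1,\Sigma_2$;
\item[(b)] $w=x_n^{1-2s}$ with $s\in(0,1)$, where $\Omega\subset\{x_n>0\}$ and $\Sigma_2\not\subset\{x_n=0\}$.
\end{itemize}
Question (Q2) of \cite{CR21} asks whether the bulk and boundary potentials can be recovered together when the bulk potentials reach the boundary. In \cite[Theorem 2]{CR21} this is proved in case (b), for smooth $\Omega$ with flat part $\Sigma_1$, under the assumptions
\begin{align}\label{eq:restrictions}
s>\tfrac12,\qquad n\geq4,\qquad A=0,\qquad \overline{\Sigma_1\cup\Sigma_2}=\p\Omega.
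\end{align}
(There the dimension is called $n+1$, and $V,q$ have the opposite sign.) For $w=1$, simultaneous recovery is obtained when $n\geq3$, $A\in C^1$ and the bulk potentials have compact support \cite[Theorem 1]{CR21}.

\subsection{Main results}
None of the assumptions in \eqref{eq:restrictions} is needed.

\begin{thm}\label{thm:main}
Let $n\geq2$, let $\Omega,\Sigma_1,\Sigma_2$ be as above and let $w$ satisfy (W1) and (W2). Let $(A_j,V_j,q_j)$, $j=1,2$, be as in \eqref{eq:bounded}. Then $\Lambda_{w,A_1,V_1,q_1}=\Lambda_{w,A_2,V_2,q_2}$ if and only if
\[
V_1=V_2,\qquad q_1=q_2,\qquad A_2=A_1-i\,g^{-1}\nabla g
\]
for a Lipschitz function $g:\overline\Omega\to\C\setminus\{0\}$ with $g=1$ on $\Sigma_2$. If $A_1,A_2$ are real, then $|g|=1$.
\end{thm}

This settles (Q2) for the weights (a) and (b). The article \cite{CR21} also considers $w=d^{1-2s}$, which violates (W2) if $s\neq\frac12$. For that weight we only treat bulk potentials which vanish near one point of $\Sigma_2$ (Remark \ref{rmk:degenerate}), and we leave the general case open.

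If there are no bulk potentials, the weight itself can be recovered.

\begin{thm}\label{thm:cond}
Let $n\geq2$ and let $\Omega,\Sigma_1,\Sigma_2$ be as above, where $\Sigma_1$ may be empty. Let $w_1,w_2:\overline\Omega\to(0,\infty)$ be Lipschitz and let $q_1,q_2\in L^\infty(\Sigma_1,\R)$. If $\Lambda_{w_1,0,0,q_1}=\Lambda_{w_2,0,0,q_2}$, then $w_1=w_2$ and $q_1=q_2$.
\end{thm}

Both theorems are deduced from an interior statement in which boundary conditions play no role.

\begin{defi}
An operator in an open set $U\subset\R^n$ is \emph{admissible} if it has the form
\begin{align}\label{eq:admissible}
Lu=-\D u+b\cdot\nabla u+\nabla\cdot(b'u)+b_0u
\end{align}
with complex coefficients $b,b',b_0\in L^\infty_{loc}(U)$. A \emph{Green operator} for $L$ is a continuous linear map $G:H^{-1}_c(U)\to H^1_{loc}(U)$ with $LG=I$ on $H^{-1}_c(U)$ and $GL=I$ on $H^1_c(U)$. Here the subscript $c$ indicates compact support. Two Green operators \emph{agree on} an open set $W$ if $G_1F=G_2F$ in $W$ for all $F\in H^{-1}_c(W)$.
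\end{defi}

\begin{thm}\label{thm:Green}
Let $U\subset\R^n$, $n\geq2$, be open and connected. Let $L_1,L_2$ be admissible in $U$, with Green operators $G_1,G_2$ which agree on a ball $U_0\subset U$. Then there is a locally Lipschitz function $g:U\to\C\setminus\{0\}$ with $g=1$ in $U_0$ such that
\[
L_1=gL_2g^{-1}\quad\mbox{and}\quad G_1=gG_2g^{-1}\quad\mbox{in }U.
\]
\end{thm}

Let us describe the argument. Near the boundary of the set where the Green operators agree, Runge approximation gives an operator $T$ which turns solutions for $L_2$ into solutions for $L_1$. We measure the functional $T_x:u\mapsto Tu(x)$ against a Gaussian of width $r(x)$ centred at $x$. Its moments with respect to harmonic polynomials solve a first order system, in which the coefficients of $L_1$ and $L_2$ enter only through bounded terms. A Carleman estimate for this system shows that the norm of $T_x$ is $r^{-o(1)}$ along a sequence $r\to0$. Since solutions are H\"older continuous, $T_x$ must be a multiple of the evaluation at $x$. This multiple is the gauge $g(x)$.

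\subsection{Relation to the literature}
For $n\geq3$, partial data results long required knowledge of the potential near the boundary \cite{AU04} or conditions on the geometry \cite{KSU07,I07}. For $n=2$, arbitrary measurement sets and sufficiently smooth first order terms were treated in \cite{IUY12}.

The local problem for smooth metrics and conductivities in dimension $n\geq3$ was recently solved in \cite{O26}. The result closest to ours is due to C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU26}. On smooth manifolds they recover \emph{smooth} $A$ and $V$ if $n\geq3$ (Theorem 1.1 there), and bounded $V$ if $n\geq2$ and $A$ is \emph{smooth and known} (Corollary 1.6 there). The latter result yields uniqueness for $C^{1,1}$ conductivities. This is noted in \cite{FK26}, where the smooth isotropic case is proved by complex geometric optics. Bounded conductivities in the plane are treated in \cite{H26}, so Theorem \ref{thm:cond} is known if $n=2$ and $\Sigma_1=\emptyset$.

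These works concern non-degenerate equations with a known condition on the inaccessible boundary. To our knowledge, Theorem \ref{thm:main}, and Theorem \ref{thm:cond} for $n\geq3$, are new even in that setting. They extend the full data theorems for bounded magnetic potentials \cite{KU14} and for Lipschitz conductivities \cite{CaR16} to arbitrary local data. Unlike \cite{O26,CFKU26}, we do not consider anisotropic metrics.

We use no result of \cite{O26,CFKU26}, but we owe the overall strategy to \cite{O26}. There a transfer functional is represented on shrinking spheres and estimated by comparing degree raising and lowering operators, as in tensor tomography (see also \cite{PS23}). Our globalization also follows \cite{O26} and \cite{LLS20}. The new ingredient is the use of Gaussian norms and of orthogonal projections onto the space of solutions. With these, no coefficient is ever differentiated and no mixed Green kernel has to be continued. The derivative of the projections is estimated in the spirit of \cite{B09}. We further use the duality approach to Runge approximation from \cite{RS19}, a Kelvin transform as in \cite{DKSU09}, and a splitting argument of the type used in \cite[Proposition 6.1]{CR21}.

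\subsection{Organization of the article}
Section \ref{sec:not} collects auxiliary results. In Section \ref{sec:well} we pass from boundary measurements to Green operators. Sections \ref{sec:Gauss} and \ref{sec:Carl} lead to the Carleman estimate, which we apply to transfer operators in Section \ref{sec:rigid}. Theorem \ref{thm:Green} is proved in Section \ref{sec:Runge}, and Theorems \ref{thm:main} and \ref{thm:cond} in Section \ref{sec:final}.

\section{Notation and Auxiliary Results}\label{sec:not}

\subsection{Admissible operators}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\|\cdot\|$ for $L^2$ norms. Solutions are weak solutions in $H^1_{loc}$. Transposes refer to the bilinear pairing. If $G$ is a Green operator for $L$, then $L^t$ is admissible and $G^t$ is a Green operator for it. If $G_1,G_2$ agree on $W$, then so do $G_1^t,G_2^t$. In this case $L_1=L_2$ in $W$, since $G_1L_2v=v$ in $W$ for $v\in H^1_c(W)$.

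We set $\beta(L)=b+b'$. For smooth $\chi$ and for nowhere vanishing, locally Lipschitz $g$ we have
\begin{align}
[L,\chi]u&=-2\nabla\chi\cdot\nabla u-u\D\chi+u\,\beta(L)\cdot\nabla\chi,\label{eq:commutator}\\
\beta(g^{-1}Lg)&=\beta(L)-2g^{-1}\nabla g,\label{eq:drift}
\end{align}
and $g^{-1}Lg$ is admissible. By \eqref{eq:commutator}, $\beta(L)$ depends only on the operator $L$.

Solutions of $Lu=0$ satisfy Caccioppoli's inequality, and by the $L^p$ theory for $\D$ they lie in $W^{1,p}_{loc}$ for all $p<\infty$. If the coefficients are bounded by one and $r\leq1$, then
\begin{align}\label{eq:Holder}
\|u\|_{L^\infty(B_{r/2}(x))}+r^{1/2}[u]_{C^{1/2}(B_{r/2}(x))}\leq Cr^{-n/2}\|u\|_{L^2(B_r(x))}.
\end{align}

\subsection{Splitting and propagation of smallness}
The next lemma allows us to insert divergence form terms into Carleman estimates.

\begin{lem}\label{lem:split}
Let $O\subset\R^n$ be open and bounded, let $m,\omega>0$ be Lipschitz on $\overline O$, and let $\chi\in C_c^\infty(O,[0,1])$. Assume that $|\nabla\omega|\leq C_0m\omega$, $|\nabla\chi|\leq C_0m$ and $|\D\chi|\leq C_0m^2$. If $F\in L^2$ is supported in $\{\chi=1\}$, then there are $u\in H^1$ and $f\in L^2$, supported in $\supp\chi$, with
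\[
\nabla\cdot F=\D u+f,\qquad \|\omega\nabla u\|+\|\omega mu\|+\|\omega m^{-1}f\|\leq C\|\omega F\|.
\]
The constant depends only on $C_0$.
\end{lem}

\begin{proof}
Let $v\in H^1_0(O)$ solve $\D v-(1+4C_0^2)m^2v=\nabla\cdot F$. Testing with $\omega^2\overline v$ and using Young's inequality gives $\|\omega\nabla v\|+\|\omega mv\|\leq C\|\omega F\|$. We take $u=\chi v$ and $f=-(1+4C_0^2)m^2\chi v-[\D,\chi]v$.
\end{proof}

\begin{lem}[Three balls]\label{lem:three}
Let $L$ be admissible with bounded coefficients and let $Lu=0$ in $B_{r_3}$. If $0<r_1<r_2<r_3$ and $0<\theta<(r_2^{-1}-r_3^{-1})/(r_1^{-1}-r_3^{-1})$, then
\[
\|u\|_{L^2(B_{r_2})}\leq C\|u\|_{L^2(B_{r_1})}^\theta\|u\|_{L^2(B_{r_3})}^{1-\theta},
\]
with $C$ independent of $u$. In particular, unique continuation from open sets holds for admissible operators.
\end{lem}

\begin{proof}
The function $\varphi=|x|^{-1}$ satisfies $\nabla^2\varphi(\xi,\xi)+\nabla^2\varphi(\nabla\varphi,\nabla\varphi)=|x|^{-7}>0$ whenever $\xi\perp\nabla\varphi$ and $|\xi|=|\nabla\varphi|$. By \cite[Theorem 8.3.1]{H63}, for large $t$ and for $v\in H^2$ supported in a fixed annulus,
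\[
t^{3/2}\|e^{t\varphi}v\|+t^{1/2}\|e^{t\varphi}\nabla v\|\leq C\|e^{t\varphi}\D v\|.
\]
If $v\in H^1$ and $\D v=f+\nabla\cdot F$, we subtract the function from Lemma \ref{lem:split} with $m=t$ and $\omega=te^{t\varphi}$. This gives the same estimate with right hand side $C(\|e^{t\varphi}f\|+t\|e^{t\varphi}F\|)$. Hence $\D$ may be replaced by $L$. We now take $v=\chi u$, where $\nabla\chi$ is supported in thin shells just inside $\p B_{r_1}$ and $\p B_{r_3}$, use Caccioppoli's inequality and optimize in $t$.
\end{proof}

\subsection{Harmonic polynomials}
Let $\gamma$ be the standard Gaussian measure on $\R^n_z$. Let $\cH_k\subset L^2(\gamma)$ be the space of homogeneous harmonic polynomials of degree $k$, with inner product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$. These spaces are mutually orthogonal. We write $Z_j^*=\p_{z_j}:\cH_{k+1}\to\cH_k$. Its adjoint is $z_j-\p_{z_j}$ followed by the projection onto $\cH_{k+1}$, that is,
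\[
Z_jh=z_jh-\tfrac12\kappa_k|z|^2\p_{z_j}h\quad\mbox{for }h\in\cH_k,
\]
where $\kappa_0=0$ and $\kappa_k=2/(2k+n-2)\leq1/k$ for $k\geq1$. By taking adjoints we see that $\sum_jZ_j^2=0$. Differentiating the formula for $Z_jh$ and projecting onto $\cH_k$ gives
\begin{align}\label{eq:ZZ}
Z_i^*Z_j=\delta_{ij}+Z_jZ_i^*-\kappa_kZ_iZ_j^*\quad\mbox{on }\cH_k.
\end{align}
An integration by parts and the trace of \eqref{eq:ZZ} yield
\begin{align}\label{eq:Znorm}
\sum_j|Z_j^*h|^2=k|h|^2,\qquad (k+1)|h|^2\leq\sum_j|Z_jh|^2\leq(k+n)|h|^2.
\end{align}

\begin{lem}\label{lem:Q}
For $v=(v_1,\dots,v_n)\in\cH_k^n$ let
\[
Q_k(v)=\sum_i|v_i|^2-\kappa_k\sum_{i,j}\langle Z_j^*v_i,Z_i^*v_j\rangle+\frac1{(k+1)^2}\Big|\sum_iZ_i^*v_i\Big|^2.
\]
Then $0\leq Q_k(v)\leq C|v|^2$, and $Q_k(\xi_1h,\dots,\xi_nh)\geq c|\xi|^2|h|^2$ for $\xi\in\R^n$ and $h\in\cH_k$. The constants $C,c>0$ depend only on $n$.
\end{lem}

\begin{proof}
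By \eqref{eq:Znorm} the double sum has modulus at most $k|v|^2$, which gives the first claim. For the second one we may assume that $\xi=e_1$ and $|h|=1$. Then $Q_k=1-(\kappa_k-(k+1)^{-2})t$, where $t=|\p_1h|^2\leq k$. This settles the case $k\leq1$. Let $k\geq2$ and $N_1=(z_1-\p_1)\p_1$. We have $t=\langle N_1h,h\rangle$ and $|N_1h|^2=|\p_1^2h|^2+t$ in $L^2(\gamma)$. As $h$ is harmonic,
\[
t^2-t\leq|\p_1^2h|^2\leq(n-1)\sum_{j\geq2}|\p_j^2h|^2\leq(n-1)k(k-t).
\]
If $t\geq3k/4$, the left hand side is at least $3k^2/16$. Thus $t\leq(1-c)k$ in any case, and $Q_k\geq c$.
\end{proof}

\section{Well-Posedness and Extension of the Mixed Boundary Value Problem}\label{sec:well}

Let $H^1(\Omega,w)$ be the space of $u\in H^1_{loc}(\Omega)$ with $\int_\Omega w(|u|^2+|\nabla u|^2)<\infty$.

\begin{lem}\label{lem:compact}
Under (W1), the embedding $H^1(\Omega,w)\to L^2(\Omega,w)$ is compact, and there is a compact trace operator $H^1(\Omega,w)\to L^2(\p\Omega)$.
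\end{lem}

\begin{proof}
We flatten the boundary by bi-Lipschitz coordinates $(y,t)$ with $d\sim t$. For $t,t'\in(0,2\delta)$, (W1) and the Cauchy--Schwarz inequality give
\[
|u(y,t)-u(y,t')|^2\leq C\delta^{1-\alpha}\int_0^{2\delta}w|\p_tu|^2dt.
\]
Hence the trace exists. Moreover, in the layer $t<\delta$ the function $u$ differs from its mean over $t'\in(\delta,2\delta)$ by $O(\delta^{(1-\alpha)/2})\|u\|_{H^1(\Omega,w)}$ in $L^2_yL^\infty_t$. By Rellich's theorem and $\int_0^\delta w\,dt\leq C$, both maps are norm limits of compact operators.
\end{proof}

Let $\cV=\{u\in H^1(\Omega,w):u=0\mbox{ on }\p\Omega\setminus\Sigma_1\}$ and
\[
\cB(u,v)=\int_\Omega w\big[(\nabla+iA)u\cdot(\nabla-iA)v+Vuv\big]dx+\int_{\Sigma_1}quv\,dS.
\]
By Lemma \ref{lem:compact}, $\cB$ defines a Fredholm operator $\cV\to\cV^*$ of index zero. Our assumption that zero is not an eigenvalue means that it is invertible. Thus each $f\in H^1(\Omega,w)$ determines a unique $u^f\in f+\cV$ with $\cB(u^f,v)=0$ for all $v\in\cV$. We define
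\[
\langle\Lambda_{w,A,V,q}f,h\rangle=\cB(u^f,h)
\]
for all $f,h\in C_c^\infty(\R^n)$ whose supports meet $\p\Omega$ only in $\Sigma_2$.

With $p$ as in (W2), let $Q\ni p$ be a small open cylinder in which $\p\Omega$ is a Lipschitz graph. We set
\[
\Gamma=Q\cap\p\Omega\Subset\Sigma_2,\qquad D=Q\setminus\overline\Omega,\qquad U=\Omega\cup Q.
\]
We extend $w$ from $\Gamma$ to $D$ constantly along the axis of $Q$, and we put $A=0$ and $V=t$ in $D$, where $t>0$ is a constant. Then
\begin{align}\label{eq:Lext}
L=-w^{-1}(\nabla+iA)\cdot w(\nabla+iA)+V
\end{align}
is admissible in $U$, and $\beta(L)=-\nabla\log w-2iA$. Let $\widetilde\cV$ consist of all $u\in H^1(U,w)$ which vanish on $\p D\setminus\Gamma$ and on $\p\Omega\setminus(\Gamma\cup\Sigma_1)$. Let $\widetilde\cB$ be defined like $\cB$, with $U$ in place of $\Omega$.

\begin{prop}\label{prop:extension}
Let $(w_j,A_j,V_j,q_j)$, $j=1,2$, satisfy \eqref{eq:bounded}, (W1) and (W2) with the same point $p$, and let their Dirichlet-to-Neumann maps be equal. Assume that $w_1,w_2$ are comparable and coincide on $\Gamma$. If $t$ is large, both forms $\widetilde\cB_j$ are invertible on $\widetilde\cV$, and
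\[
G_jF\in\widetilde\cV,\qquad\widetilde\cB_j(G_jF,v)=\langle F,w_jv\rangle\quad\mbox{for all }v\in\widetilde\cV
\]
defines Green operators for $L_j$ which agree on $D$.
\end{prop}

\begin{proof}
\emph{Step 1: Invertibility.} By the Fredholm alternative it suffices to prove injectivity. Suppose that there are $t_k\to\infty$ and corresponding null solutions $u_k$ of norm one. Testing with $\overline{u_k}$ gives
\[
c+t_k\|u_k\|_{L^2(D,w)}^2\leq C\big(\|u_k\|_{L^2(U,w)}^2+\|u_k\|^2_{L^2(\Sigma_1)}\big).
\]
By compactness, a subsequence converges weakly to some $u\neq0$ which vanishes in $D$. Then $u|_\Omega\in\cV$ is a non-trivial null solution for $\cB_j$, which is excluded. So $G_j$ is well defined. It is a Green operator because $H^1_c(U)\subset\widetilde\cV\subset H^1_{loc}(U)$.

\emph{Step 2: Agreement.} Let $\chi$ be a cut-off function which equals one near $\overline Q$ and is supported close to it. By density, $\cB_1(u_1^f,h)=\cB_2(u_2^f,h)$ for all $f,h\in\chi H^1(\Omega,w_1)$. Let $F\in H^{-1}_c(D)$, $u=G_1F$ and $f=\chi u|_\Omega$, so that $u=u_1^f$ in $\Omega$. Define $u'\in\widetilde\cV$ by $u'=u_2^f$ in $\Omega$ and $u'=u$ in $D$. For $v\in\widetilde\cV$ we have $(1-\chi)v|_\Omega\in\cV$, and hence
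\[
\cB_2(u',v)=\cB_2(u_2^f,\chi v)=\cB_1(u_1^f,\chi v)=\cB_1(u,v).
\]
The integrals over $D$ coincide as well. Thus $u'=G_2F$.
\end{proof}

\section{Approximation in Gaussian Norms}\label{sec:Gauss}

In Sections \ref{sec:Gauss}--\ref{sec:rigid}, $L_1$ and $L_2$ are admissible in $\R^n$, with coefficients bounded by one and supported in $B_{1/4}$. Unless stated otherwise, constants and smallness conditions depend only on $n$. Let
\[
X=\{u\in L^2(B_4):\ u\mbox{ solves }L_2u=0\mbox{ in }B_4\},
\]
which is a closed subspace of $L^2(B_4)$. For $u\in L^2(B_4)$ we set
\[
\|u\|_{x,r}^2=\int_{B_4}|u|^2\gamma_{x,r}\,dy,\qquad\gamma_{x,r}(y)=(2\pi r^2)^{-n/2}e^{-|y-x|^2/(2r^2)}.
\]
The inner product is denoted by $(\cdot,\cdot)_{x,r}$, and the dual norm on $X^*$ again by $\|\cdot\|_{x,r}$. For $\Xi\in X^*$ we also define
\[
[\Xi]_{x,\epsilon}=\sup_{0<\rho\leq1}e^{-\epsilon^2/\rho^2}\|\Xi\|_{x,\rho}.
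\]
Finiteness of this quantity is our substitute for $\Xi$ being supported within distance $O(\epsilon)$ of $x$.

Fix $\chi\in C_c^\infty(B_1,[0,1])$ with $\chi=1$ on $B_{1/2}$, and put
\[
\phi_0(z)=\tfrac14|z|^2,\qquad\phi_R(z)=\tfrac14|z|^2-c_0R^2\chi(z/R)\quad\mbox{for }R\geq1.
\]
We choose $c_0\in(0,\frac18]$ so small that $\frac14\leq\nabla^2\phi_R\leq1$ and $|\D^2\phi_R|\leq\frac14$. Then $|z|/4\leq|\nabla\phi_R|\leq|z|$ and
\begin{align}\label{eq:phiR}
\phi_R\leq\phi_0,\qquad\phi_R\leq|z|^2-c_0R^2.
\end{align}

\begin{lem}\label{lem:approx}
Let $|x|\leq1$, let $r$ be small and let $R=0$ or $R\geq1$. Set $\phi(y)=\phi_R((y-x)/r)$, $m(y)=r^{-1}+r^{-2}|y-x|$ and $\|v\|_\phi=\|e^{-\phi}v\|+\|e^{-\phi}m^{-1}\nabla v\|$, with norms over $B_4$.
\begin{itemize}
\item[(i)] Let $L=-\D$ or $L=L_2$. For $f,F\in L^2(B_4)$ there is $v\in H^1(B_4)$ with $Lv=f+\nabla\cdot F$ and $\|v\|_\phi\leq Cr(\|e^{-\phi}m^{-1}f\|+\|e^{-\phi}F\|)$.
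\item[(ii)] If $u\in L^2(B_4)$ solves one of the equations $\D u=0$, $L_2u=0$, then there is a solution $u'$ of the other one with $\|u-u'\|_\phi\leq Cr\|e^{-\phi}u\|$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: A priori estimate.} Let $\psi\in H^2_c(\R^n_z)$ and $v=e^{\phi_R}\psi$. The commutator of the symmetric and antisymmetric parts of $e^{\phi_R}\D e^{-\phi_R}$ gives
\[
\|e^{\phi_R}\D\psi\|^2\geq\int4\nabla^2\phi_R(\nabla v,\nabla\overline v)+\big(4\nabla^2\phi_R(\nabla\phi_R,\nabla\phi_R)-\D^2\phi_R\big)|v|^2\,dz .
\]
Since $\|\nabla v\|^2+\|v\nabla\phi_R\|^2\geq\int\D\phi_R|v|^2\geq\frac12\|v\|^2$, the right hand side is at least $\frac12(\|\nabla v\|^2+\|v\nabla\phi_R\|^2)$. In the variable $y$ this yields
\[
\|e^\phi\nabla\psi\|+\|e^\phi m\psi\|\leq Cr\|e^\phi\D\psi\|.
\]
We combine this with Lemma \ref{lem:split} for $\omega=me^\phi$ and use $m^{-1}\leq r$. If $\psi\in H^1$ and $f',F'\in L^2$ are supported in $\overline{B_4}$ and $-\D\psi=f'+\nabla\cdot F'$ in $\R^n$, we obtain
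\begin{align}\label{eq:scalarCarl}
\|e^\phi\nabla\psi\|+\|e^\phi m\psi\|\leq Cr\big(\|e^\phi f'\|+\|e^\phi mF'\|\big).
\end{align}
For small $r$ the lower order terms can be absorbed, so \eqref{eq:scalarCarl} also holds if $L^t\psi=f'+\nabla\cdot F'$.

\emph{Step 2: Duality.} Let $Y=(H^1(B_4),\|\cdot\|_\phi)$. For $\psi\in C_c^\infty(B_4)$ define $\ell_\psi\in Y^*$ by $\ell_\psi(v)=\langle Lv,\psi\rangle$. We can write $\ell_\psi(v)=\int_{B_4}f'v-F'\cdot\nabla v$ with $\|e^\phi f'\|+\|e^\phi mF'\|\leq2\|\ell_\psi\|_{Y^*}$. By \eqref{eq:scalarCarl}, the functional $\ell_\psi\mapsto\langle f+\nabla\cdot F,\psi\rangle$ is well defined, and its norm is at most $Cr(\|e^{-\phi}m^{-1}f\|+\|e^{-\phi}F\|)$. The Hahn--Banach theorem and the reflexivity of $Y$ give (i).

In (ii) we test the equation for $u$ with $m^{-2}e^{-2\phi}\overline u$ times a squared cut-off function. This shows that $\|e^{-\phi}m^{-1}\nabla u\|_{L^2(B_1)}\leq C\|e^{-\phi}u\|$. It remains to apply (i) to the right hand side $(L_2+\D)u$.
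\end{proof}

Next we show that a localized functional is almost represented by a harmonic polynomial of controlled degree.

\begin{lem}\label{lem:degree}
Let $|x|\leq1$, let $\epsilon$ be small and let $0<r\leq\epsilon$. For $\Xi\in X^*$ set
\[
K=\frac{20\epsilon^2}{c_0r^2},\qquad\cN(\Xi)=\|\Xi\|_{x,r}+\epsilon^{-1}[\Xi]_{x,\epsilon}.
\]
Let $\tau\in X$ satisfy $\Xi=(\cdot,\tau)_{x,r}$, and extend $\tau$ by zero. Then there is a harmonic polynomial $P$ of degree less than $K$ with
\[
\|\tau-P\|_{L^2(\R^n,\gamma_{x,r})}\leq Cr\cN(\Xi).
\]
Moreover, $\||y-x|\tau\|_{x,r}\leq C\epsilon\cN(\Xi)$.
\end{lem}

\begin{proof}
We write $z=(y-x)/r$. By Lemma \ref{lem:approx} there is a harmonic function $h$ in $B_4$ with $\|\tau-h\|_{x,r}\leq Cr\|\tau\|_{x,r}$. Let $P=\sum_{k<K}P_k$ consist of the terms of degree $k<K$ in its Taylor series at $x$, and let $h'=h-P$. Terms of different degrees are orthogonal on spheres about $x$.

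\emph{Step 1: Low degrees.} By homogeneity,
\[
\int_{|z|>1/r}|P_k|^2d\gamma\leq e^{-1/(4r^2)}\int|P_k|^2e^{|z|^2/4}d\gamma=e^{-1/(4r^2)}2^{k+n/2}\int|P_k|^2d\gamma.
\]
If $k<K$ and $\epsilon$ is small, the factor on the right is at most $r^2$. Hence
\begin{align}\label{eq:low}
\|P\|_{L^2(\R^n,\gamma_{x,r})}\leq C\|\tau\|_{x,r},\qquad\|P\|_{L^2(\R^n\setminus B_1(x),\gamma_{x,r})}\leq Cr\|\tau\|_{x,r}.
\end{align}
As $P$ and $h'$ are orthogonal over $B_1(x)$, we infer that $|(h',P)_{x,r}|\leq Cr\|\tau\|_{x,r}\|h'\|_{x,r}$.

\emph{Step 2: High degrees.} Let $R=\sqrt K/2$. Since $h'$ only has terms of degree at least $K$,
\[
\int_{|z|<R}|h'|^2e^{-2\phi_R}\leq e^{K/2}4^{-K}\int_{|z|<2R}|h'|^2\leq e^K4^{-K}\int_{|z|<2R}|h'|^2e^{-2\phi_0}.
\]
Outside this ball $\phi_R=\phi_0$, so $\|e^{-\phi_R}h'\|\leq2\|e^{-\phi_0}h'\|$. By Lemma \ref{lem:approx}(ii) with the weight $\phi_R$, and by \eqref{eq:phiR}, there is $u\in X$ with
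\[
\|u-h'\|_{x,r}\leq Cr\|h'\|_{x,r},\qquad\|u\|_{x,r/2}\leq Ce^{-c_0R^2}\|h'\|_{x,r}.
\]
Here $c_0R^2=5\epsilon^2/r^2$. Thus $|\Xi(u)|\leq Ce^{-\epsilon^2/r^2}[\Xi]_{x,\epsilon}\|h'\|_{x,r}$. As $e^{-\epsilon^2/r^2}\leq r/\epsilon$, it follows that $|(h',\tau)_{x,r}|\leq Cr\cN(\Xi)\|h'\|_{x,r}$.

\emph{Step 3: Conclusion.} Pairing $h'=\tau+(h-\tau)-P$ with $h'$ now gives $\|h'\|_{x,r}\leq Cr\cN(\Xi)$. Together with \eqref{eq:low} this proves the first claim. The second one follows from the first, since $|y-x|\leq5$ in $B_4$ and $\int|z|^2|P_k|^2d\gamma=(2k+n)\int|P_k|^2d\gamma$.
\end{proof}

\section{On a Carleman Estimate for Functionals on Solutions}\label{sec:Carl}

We now let the width of the Gaussian depend on its centre. For $\varrho>0$ and $\lambda\geq1$ we set
\[
r=r(x)=\varrho\,e^{-\lambda|x|^2}.
\]
The operator $L_1$ acts on $X^*$-valued functions in the variable $x$.

\begin{prop}[Carleman estimate]\label{prop:Carl}
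There are $\lambda_0,C>1$, depending only on $n$, with the following property. Let $\lambda\geq\lambda_0$, $\epsilon=\lambda^{-5}$ and $\varrho>0$. Let $\Theta\in H^1(\R^n,X^*)$ be supported in $\{|x|\leq1,\ r(x)\leq\epsilon\}$, with $L_1\Theta\in L^2(\R^n,X^*)$. Then
\[
\int\|\Theta\|_{x,r}^2+r^2\|\nabla\Theta\|_{x,r}^2\,dx\leq C\int r^2\|L_1\Theta\|_{x,r}^2+\epsilon^{-2}\big([\Theta]_{x,\epsilon}^2+[\nabla\Theta]_{x,\epsilon}^2\big)\,dx.
\]
\end{prop}

We first prove an estimate for a model system. For sequences $a=(a_k)_{k\geq0}$ of functions $a_k:\R^n_x\to\cH_k$ we put $a_{-1}=0$ and
\[
|a|_r^2=\sum_kr^{-2k}|a_k|^2,\qquad(D_ja)_k=\p_{x_j}a_k+Z_ja_{k-1}.
\]
From now on $\nabla$ and $\D$ act on $a_k$ in $x$. Since $\sum_jZ_j^2=0$, we have $\sum_jD_j^2=\D+2Z\cdot\nabla$.

\begin{lem}\label{lem:model}
Let $1\leq\mu\leq\lambda$ and let $\sigma\lambda^4>0$ be sufficiently small. Let $a\in H^1$ and $a^1,\dots,a^n\in L^2$ be finite sequences whose $k$-th entries are supported in $\{|x|\leq1,\ r\sqrt{k+1}\leq\sigma\}$. Set $F^j=D_ja-a^j$ and assume that $f=\sum_jD_ja^j\in L^2$. Then
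\[
\mu\int e^{2\mu|x|^2}\Big(|a|_r^2+r^2\sum_j|a^j|_r^2\Big)dx\leq C\mathcal R,\qquad\mathcal R:=\int e^{2\mu|x|^2}\Big(\sum_j|F^j|_r^2+r^2|f|_r^2\Big)dx.
\]
\end{lem}

\begin{proof}
Let $\|\cdot\|_k$ and $(\cdot,\cdot)_k$ refer to the measure $W_k\,dx$, where $W_k=r^{2-2k}e^{2\mu|x|^2}$. With respect to it, the adjoint of $\p_j$ is $-E^k_j$, where
\[
E^k=\nabla+\mu_kx,\qquad\mu_k=4(\mu+(k-1)\lambda),\qquad[\p_i,E_j^k]=\mu_k\delta_{ij}.
\]
For $k\geq0$ we have $4\mu(k+1)\leq\mu_{k+1}\leq4\lambda(k+1)$. The commutation relation gives the following cases of Tr\`eves' identity for $v\in H^2_c$:
\begin{align}
\|\nabla v\|_k^2&=\|E^kv\|_k^2+n\mu_k\|v\|_k^2,\label{eq:Treves1}\\
\|\D v\|_k^2&=\|E^k\cdot E^kv\|_k^2+2\mu_k\big(\|\nabla v\|_k^2+\|E^kv\|_k^2\big).\label{eq:Treves2}
\end{align}
In Steps 1 and 2 we consider an arbitrary finite sequence $a\in H^2$ with $a_k$ supported in the closure of $O_k=\{|x|<2,\ r\sqrt{k+1}<2\sigma\}$. We claim that
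\begin{align}\label{eq:second}
\mu\,\mathcal E(a)\leq CI(a),
\end{align}
where
\[
\mathcal E(a)=\sum_k(k+1)\|a_k\|_{k+1}^2+\|\nabla a_k\|_k^2,\qquad I(a)=\sum_k\frac{\|\D a_k+2Z\cdot\nabla a_{k-1}\|_k^2}{k+1}.
\]
We abbreviate $e_k=\|\nabla a_k\|_{k+1}+(k+1)\|a_k\|_{k+1}$.

\emph{Step 1: The mixed terms.} Let $u=a_{k+1}$, $v=a_k$ and $E=E^{k+1}$. Since $[\D,E_j]=2\mu_{k+1}\p_j$, integration by parts gives
\[
(\D u,Z\cdot\nabla v)_{k+1}=-(Z^*\cdot Eu,E\cdot Ev)_{k+1}+2\mu_{k+1}(Z^*\cdot\nabla u,v)_{k+1}.
\]
We insert $E=E^{k+2}-4\lambda x$ in the first factor and $E=E^k+4\lambda x$ in the second. This yields
\begin{align*}
(\D u,Z\cdot\nabla v)_{k+1}={}&-(Z^*\cdot E^{k+2}u,E^k\cdot E^kv)_{k+1}\\
&-\big(Z^*\cdot E^{k+2}u,(8\lambda x\cdot E+4n\lambda-16\lambda^2|x|^2)v\big)_{k+1}\\
&-4\lambda(\nabla(x\cdot Z^*u),Ev)_{k+1}+2\mu_{k+1}(Z^*\cdot\nabla u,v)_{k+1}.
\end{align*}
By $W_{k+1}=r^2W_{k+2}$, the support condition, \eqref{eq:Znorm} and \eqref{eq:Treves1},
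\[
\|Z^*\cdot E^{k+2}u\|_{k+1}+\|\nabla(x\cdot Z^*u)\|_{k+1}+\|Z^*\cdot\nabla u\|_{k+1}\leq C\sigma e_{k+1},\qquad\|Ev\|_{k+1}\leq e_k.
\]
So the last three terms are bounded by $C\lambda^2\sigma e_ke_{k+1}$. For the first one we use $W_{k+1}^2=W_kW_{k+2}$ and obtain
\[
\frac4{k+2}\big|(Z^*\cdot E^{k+2}u,E^k\cdot E^kv)_{k+1}\big|\leq\frac{\|E^k\cdot E^kv\|_k^2}{k+1}+\frac{4(k+1)}{(k+2)^2}\|Z^*\cdot E^{k+2}u\|_{k+2}^2.
\]
By \eqref{eq:Treves2}, $\|E^k\cdot E^kv\|_k^2\leq\|\D v\|_k^2$ if $k\geq1$. For $k=0$ this holds up to an error $C\lambda^3\sigma^2e_0^2$. When we expand the squares in $I(a)$, the terms $\|\D a_k\|_k^2$ therefore cancel, and
\begin{align}\label{eq:Ilower}
I(a)\geq\sum_k\frac{4J_k}{k+2}-C\lambda^2\sigma\sum_k\frac{e_k^2}{k+1},
\end{align}
where
\[
J_k=\|Z\cdot\nabla a_k\|_{k+1}^2-\frac{k(k+2)}{(k+1)^2}\|Z^*\cdot E^{k+1}a_k\|_{k+1}^2.
\]

\emph{Step 2: Positivity.} With $v$ and $E$ as before, two integrations by parts give
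\[
\|Z\cdot\nabla v\|_{k+1}^2=\sum_{i,j}(Z_i^*Z_jE_iv,E_jv)_{k+1}+\mu_{k+1}\sum_j\|Z_jv\|_{k+1}^2.
\]
By \eqref{eq:ZZ} and \eqref{eq:Znorm} this implies
\begin{align}\label{eq:Jlower}
J_k\geq\int Q_k(Ev)W_{k+1}dx+4\mu(k+1)^2\|v\|_{k+1}^2.
\end{align}
The function $\tilde v=W_{k+1}^{1/2}v$ satisfies $\nabla\tilde v=W_{k+1}^{1/2}(Ev-\frac12\mu_{k+1}xv)$. Plancherel's theorem and Lemma \ref{lem:Q} show that
\[
c\|\nabla\tilde v\|^2\leq\int Q_k(\nabla\tilde v)dx\leq2\int Q_k(Ev)W_{k+1}dx+C\lambda^2(k+1)^2\|v\|_{k+1}^2.
\]
Hence $e_k^2\leq C\lambda^2J_k$. As $\sigma\lambda^4$ is small, \eqref{eq:Ilower} gives $\sum_kJ_k/(k+1)\leq CI(a)$. Finally,
\[
\mu\|\nabla a_k\|_k^2\leq\frac{4\mu\sigma^2e_k^2}{k+1}\leq\frac{CJ_k}{k+1}.
\]
Together with \eqref{eq:Jlower}, this proves \eqref{eq:second}.

\emph{Step 3: Conclusion.} Let $a,a^j$ be as in the statement. Then $(\D+2Z\cdot\nabla)a=f+Z\cdot F+\nabla\cdot F$. We apply Lemma \ref{lem:split} to the components of $F_k$ in $O_k$, with $\omega=W_{k+1}^{1/2}$ and $m=\sqrt{k+1}/r$. Note that $m\geq\lambda(k+1)$ in $O_k$. As $\chi$ we take a product of cut-off functions of $|x|$ and of $r\sqrt{k+1}/\sigma$, so that $|\nabla\chi|\leq C\lambda$ and $|\D\chi|\leq C\lambda^2$. We obtain $\nabla\cdot F_k=\D u_k+f'_k$ with
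\[
\|\nabla u_k\|_{k+1}^2+(k+1)\|u_k\|_{k+2}^2+(k+1)^{-1}\|f'_k\|_k^2\leq C\|F_k\|_{k+1}^2.
\]
Since $\mathcal R=\sum_k\|F_k\|_{k+1}^2+\|f_k\|_k^2$, this gives $\mathcal E(u)\leq C\sigma^2\mathcal R$. Moreover,
\[
(\D+2Z\cdot\nabla)(a-u)=f+Z\cdot F+f'-2Z\cdot\nabla u.
\]
Thus $a-u\in H^2$ and $I(a-u)\leq C\mathcal R$. By \eqref{eq:second}, $\mu\,\mathcal E(a)\leq C\mathcal R$. This controls $|a|_r$ and $r|D_ja|_r$ as required. The bound for $a^j=D_ja-F^j$ follows because $\mu r^2\leq1$ on the support of $F^j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Carl}]
We may assume that the right hand side is finite. All pointwise estimates below are for $|x|\leq1$ and $r(x)\leq\epsilon$, and $K=K(x)$, $\cN$, $\tau$ are as in Lemma \ref{lem:degree}.

\emph{Step 1: Moments.} Let $S_x:L^2(B_4)\to X$ be the orthogonal projection for $(\cdot,\cdot)_{x,r(x)}$. The weight $\gamma_{x,r(x)}$ is smooth and positive on $\overline{B_4}$, so $S_x$ is smooth in $x$ in the operator norm. For $\Xi\in X^*$ we define $M_k(x)\Xi\in\cH_k$ by
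\[
\langle M_k(x)\Xi,h\rangle=\Xi(S_xh_x)=(h_x,\tau)_{x,r},\qquad h\in\cH_k,\quad h_x(y):=\overline{h(y-x)}.
\]
Then $r^{-k}M_k\Xi$ is the orthogonal projection of $\overline\tau(x+r\,\cdot)\in L^2(\gamma)$ onto $\cH_k$. Let $M_{<K}\Xi$ and $M_{\geq K}\Xi$ denote the two parts of the sequence $M\Xi$. By Lemma \ref{lem:degree},
\begin{align}\label{eq:moments}
|M\Xi|_r\leq\|\Xi\|_{x,r}\leq|M_{<K}\Xi|_r+Cr\cN(\Xi),\qquad|M_{\geq K}\Xi|_r\leq Cr\cN(\Xi).
\end{align}

\emph{Step 2: Derivatives of the moments.} Let $\Xi$ be fixed and put $\ell_j(y)=\p_{x_j}\log\gamma_{x,r(x)}(y)$. We differentiate the identity $(v-S_xv,u)_{x,r(x)}=0$, where $v\in L^2(B_4)$ and $u\in X$. This gives
\[
((\p_jS_x)v,u)_{x,r}=\big((1-S_x)v,(1-S_x)(\ell_ju)\big)_{x,r}.
\]
Since $\p_{x_j}h_x=-(Z_j^*h)_x$, every harmonic polynomial $h=\sum h_k$, $h_k\in\cH_k$, satisfies
\begin{align}\label{eq:DM}
\sum_k\langle(D_jM\Xi)_k,h_k\rangle=\big((1-S_x)h_x,(1-S_x)(\ell_j\tau)\big)_{x,r}.
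\end{align}
By Lemma \ref{lem:approx}(ii), the first factor has norm at most $Cr(\sum_kr^{2k}|h_k|^2)^{1/2}$. Up to a term independent of $y$, we have $\ell_j=r^{-2}(y_j-x_j-2\lambda x_j|y-x|^2)$. By \eqref{eq:commutator},
\[
L_2(\ell_j\tau)=-2\nabla\cdot(\tau\nabla\ell_j)+(\D\ell_j+\beta(L_2)\cdot\nabla\ell_j)\tau .
\]
Lemma \ref{lem:approx}(i), Lemma \ref{lem:degree} and $\lambda\epsilon\leq1$ thus show that
\[
\|(1-S_x)(\ell_j\tau)\|_{x,r}\leq Cr^{-1}\|(1+\lambda|y-x|)\tau\|_{x,r}\leq Cr^{-1}\cN(\Xi).
\]
The powers of $r$ in \eqref{eq:DM} cancel, and we obtain $|D_jM\Xi|_r\leq C\cN(\Xi)$.

\emph{Step 3: Truncation.} Let $\vartheta$ be smooth with $0\leq\vartheta\leq1$, $\vartheta=1$ on $(-\infty,2]$ and $\vartheta=0$ on $[3,\infty)$. Set $\vartheta_k=\vartheta(k/K(x))$ and $\widetilde M_k=\vartheta_kM_k$. Then
\[
(D_j\widetilde M\Xi)_k=\vartheta_k(D_jM\Xi)_k+(\p_j\vartheta_k)M_k\Xi+(\vartheta_{k-1}-\vartheta_k)Z_jM_{k-1}\Xi.
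\]
The last two terms only involve moments of degree between $K$ and $3K$. We have $|\p_j\vartheta_k|\leq C\lambda$ and $|\vartheta_{k-1}-\vartheta_k|\leq C/K$. So their norm $|\cdot|_r$ is at most $C(\lambda+\epsilon^{-1})|M_{\geq K}\Xi|_r$. For small $\epsilon$, \eqref{eq:moments} and Step 2 therefore give
\begin{align}\label{eq:truncated}
|D_j\widetilde M\Xi|_r\leq C\cN(\Xi),\qquad\cN(\Xi)\leq2|\widetilde M\Xi|_r+2\epsilon^{-1}[\Xi]_{x,\epsilon}.
\end{align}

\emph{Step 4: Conclusion.} Let $b,b',b_0$ be the coefficients of $L_1$ and set $\Theta^j=\p_j\Theta-b'_j\Theta$. Then
\[
\sum_j\p_j\Theta^j=b\cdot\nabla\Theta+b_0\Theta-L_1\Theta.
\]
The sequences $a=\widetilde M\Theta$ and $a^j=\widetilde M\Theta^j$ are finite. They satisfy the support condition of Lemma \ref{lem:model} with $\sigma=C\epsilon$, and $\sigma\lambda^4=C/\lambda$ is small. By the product rule, \eqref{eq:moments} and \eqref{eq:truncated},
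\begin{align*}
\sum_j|F^j|_r+r|f|_r&\leq C\Big(\cN(\Theta)+r\sum_j\cN(\Theta^j)+r\|L_1\Theta\|_{x,r}\Big)\\
&\leq C\Big(|a|_r+r\sum_j|a^j|_r+r\|L_1\Theta\|_{x,r}+\epsilon^{-1}\big([\Theta]_{x,\epsilon}+[\nabla\Theta]_{x,\epsilon}\big)\Big).
\end{align*}
We fix $\mu=\mu(n)$ so large that the terms with $a$ and $a^j$ are absorbed in Lemma \ref{lem:model}, and we take $\lambda_0\geq\mu$. The second inequality in \eqref{eq:truncated} turns the resulting bound for $a,a^j$ into the claim.
\end{proof}

\section{Rigidity of Transfer Operators}\label{sec:rigid}

We now consider an operator which is the identity outside a ball and which maps $X$ to solutions for $L_1$, up to an error located in a much smaller ball.

\begin{prop}\label{prop:rigid}
There are $0<\rho_0<\rho_1<\frac1{12}$, depending only on $n$, with the following property. Let $T:X\to H^1_{loc}(B_4)$ be linear. Assume that for some constant $C_T$ and all $u\in X$
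\begin{itemize}
\item[(i)] $Tu=u$ outside $B_{\rho_1}$, and $\|Tu\|_{H^1(B_{\rho_1})}\leq C_T\|u\|_{L^2(B_{2\rho_1})}$;
\item[(ii)] $L_1Tu$ is supported in $\overline{B_{\rho_0}}$, and $\|L_1Tu\|_{L^2}\leq C_T\|u\|_{L^2(B_{\rho_0})}$.
\end{itemize}
Then near each point of $\p B_{\rho_1}$ we have $L_1=gL_2g^{-1}$, for a nowhere vanishing Lipschitz function $g$ which equals one outside $B_{\rho_1}$.
\end{prop}

\begin{proof}
Let $\lambda_0\geq2$ be as in Proposition \ref{prop:Carl} and let $\lambda_1\geq\lambda_0$. We set $t_0=0$, $t_1=\lambda_1^{-1/2}$ and
\[
\lambda_{j+1}=\lambda_j^2,\quad t_{j+1}=t_j+\lambda_j^{-1/2}\quad(j\geq1),\qquad\epsilon_j=\lambda_j^{-5},\qquad\rho_1=\frac{\epsilon_0}4,\qquad\rho_0=\frac{\epsilon_1}{21}.
\]
We fix $\lambda_1$ so large that $t_\infty=\lim t_j<\rho_1^2/4$ and $e^{-\sqrt{\lambda_j}}\leq\epsilon_j/7$ for all $j\geq1$.

\emph{Step 1: Initial bounds.} Let $B\Subset B'\subset B_4$ be balls. Let $P$ be a linear map from $X$ to $L^2(O)$, $O$ open, with $\|Pu\|\leq C\|u\|_{L^2(B)}$. Choose $u_i\in X$ which form an orthonormal basis of the closure of $X$ in $L^2(B')$. By \eqref{eq:Holder}, $\sum|u_i|^2$ is bounded in $B$, so $k=(\sum|Pu_i|^2)^{1/2}\in L^2(O)$. Hence
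\[
P_x(u)=\sum_i(u,u_i)_{L^2(B')}Pu_i(x)
\]
defines an element of $L^2(O,X^*)$ with $P_x(u)=Pu(x)$ almost everywhere. It satisfies $|P_x(u)|\leq k(x)\|u\|_{L^2(B')}$. In particular, $[P_x]_{x,\epsilon}\leq Ck(x)$ whenever $B'\subset B_\epsilon(x)$.

We apply this to $T$ and $\nabla T$ in $B_{\rho_1}$, with $B'=B_{3\rho_1}$. We cover the rest of $B_1$, where $Tu=u$, by balls of radius $\rho_1$ and argue in the same way. For $L_1T$ we use $B'=B_{2\rho_0}$. We may thus regard $T$ as an element of $H^1(B_1,X^*)$, and $\int[L_1T]_{x,3\rho_0}^2dx<\infty$. We also see that
\[
N_j^2:=1+\int_{t_j\leq|x|^2\leq1}[T]_{x,\epsilon_j}^2+[\nabla T]_{x,\epsilon_j}^2\,dx
\]
is finite for $j=0$. We enlarge $N_0^2$ by adding $\int[L_1T]_{x,3\rho_0}^2dx$ to it. Finally, the elements of $X$ are harmonic outside $B_{1/4}$. Hence
\begin{align}\label{eq:outer}
\|T\|_{x,\rho}+\rho\|\nabla T\|_{x,\rho}\leq C\quad\mbox{for }\tfrac12\leq|x|\leq1,\ \rho\leq1.
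\end{align}

\emph{Step 2: Application of the Carleman estimate.} Let $\chi_0\in C_c^\infty(B_1)$ equal one on $B_{1/2}$. For $j\geq1$ let $\chi_j=\chi_0\,\zeta(\lambda_j(|x|^2-t_j))$, where $\zeta$ is smooth, $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Put $\eta_0=3\rho_0$ and $\eta_j=\epsilon_j$ for $j\geq1$. For fixed $j$ and each $i\geq0$ we apply Proposition \ref{prop:Carl} to $\Theta=\chi_jT$, with $\lambda=\lambda_j$ and
\[
r=r_i(x)=2^{-i}\eta_je^{-\lambda_j(|x|^2-t_j)}.
\]
Outside $B_{1/2}$ we have $r\|L_1\Theta\|_{x,r}\leq C$ by \eqref{eq:outer}. Inside $B_{1/2}$, $L_1\Theta$ equals $L_1T$ if $j=0$ and $[L_1,\chi_j]T$ if $j\geq1$. In both cases it is supported there in the layer $t_j\leq|x|^2\leq t_j+\lambda_j^{-1}$, and $\int_{B_{1/2}}[L_1\Theta]_{x,\eta_j}^2dx\leq C\lambda_j^4N_j^2$. In this layer $\eta_j^2/r_i^2\leq8\cdot4^i$. Therefore
\begin{align}\label{eq:step}
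\int_{t_{j+1}\leq|x|^2\leq1/4}\|T\|_{x,r_i}^2+r_i^2\|\nabla T\|_{x,r_i}^2\,dx\leq C\lambda_j^{12}N_j^2\,e^{16\cdot4^i}.
\end{align}

\emph{Step 3: Iteration.} In the domain of integration in \eqref{eq:step} we have $r_0\leq\epsilon_{j+1}/7$. Given $\rho\in(0,1]$, let $i$ be minimal with $r_i\leq\rho$. Comparing the Gaussians shows that $\|\Xi\|_{x,\rho}\leq(\rho/r_i)^{n/2}\|\Xi\|_{x,r_i}$. If $i\geq1$, then $\rho<2r_i$, and so $\epsilon_{j+1}^2/\rho^2\geq12\cdot4^i$. Consequently,
\[
[T]_{x,\epsilon_{j+1}}^2+[\nabla T]_{x,\epsilon_{j+1}}^2\leq Cr_0^{-n-2}\sum_{i\geq0}4^ie^{-24\cdot4^i}\big(\|T\|_{x,r_i}^2+r_i^2\|\nabla T\|_{x,r_i}^2\big).
\]
By \eqref{eq:step} and \eqref{eq:outer} we conclude that $N_1<\infty$ and that $N_{j+1}\leq e^{C\lambda_j}N_j$ for $j\geq1$. As $\lambda_{j+1}=\lambda_j^2$, this implies $\log N_j=O(\lambda_j^{1/2})$.

\emph{Step 4: $T$ is a multiplication operator.} Let $u,v\in X$ and $\rho_1/2\leq|x|\leq1/2$. The solution $v(x)u-u(x)v$ vanishes at $x$. By \eqref{eq:Holder}, its norm $\|\cdot\|_{x,r}$ is at most $C_{u,v}r^{1/2}$. We use \eqref{eq:step} with $i=0$ and obtain
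\[
\int_{\rho_1/2\leq|x|\leq1/2}|v\,Tu-u\,Tv|^2dx\leq C_{u,v}\,e^{-\lambda_j(\rho_1^2/4-t_\infty)}\lambda_j^{12}N_j^2.
\]
The right hand side tends to zero as $j\to\infty$. Hence $v\,Tu=u\,Tv$ in this annulus.

Let $x_*\in\p B_{\rho_1}$. Applying Lemma \ref{lem:approx}(ii) to the constant $1$ gives $u_0\in X$ with $\|u_0-1\|_{x_*,r}\leq Cr$. If $r$ is small, \eqref{eq:Holder} shows that $u_0(x_*)\neq0$. In a small ball about $x_*$ we thus have $Tu=gu$ for all $u\in X$, where $g=Tu_0/u_0$. The function $g$ lies in $W^{1,p}$ for all $p<\infty$ and equals one outside $B_{\rho_1}$. After shrinking the ball, $|g|\geq\frac12$.

\emph{Step 5: Conclusion.} In this ball $P=g^{-1}L_1g-L_2$ consists of lower order terms as in \eqref{eq:admissible}, with coefficients in $L^p$ for all $p<\infty$. It annihilates $X$. Set $\omega=\beta(L_1)-\beta(L_2)-2g^{-1}\nabla g$. If $\psi\in W^{1,p}$ for all $p<\infty$, the product rule gives
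\begin{align}\label{eq:Ppsi}
P(\psi u_0)=u_0\,\omega\cdot\nabla\psi.
\end{align}
The choice $\psi=u/u_0$ yields $\omega\cdot\nabla u=u\,\omega_0$ for all $u\in X$, where $\omega_0=\omega\cdot\nabla u_0/u_0$. Let $x$ be a Lebesgue point of $\omega$ and $\omega_0$ in the $L^2$ sense. Lemma \ref{lem:approx}(ii), applied to $y\mapsto y_l-x_l$, provides $u\in X$ such that the mean of $|u|^2+|\nabla u-e_l|^2$ over $B_r(x)$ is $O(r^2)$. We average the identity $\omega\cdot\nabla u=u\,\omega_0$ over $B_r(x)$ and let $r\to0$. This gives $\omega(x)\cdot e_l=0$. So $\omega=0$, and $g$ is Lipschitz. By \eqref{eq:Ppsi}, $P=0$.
\end{proof}

\section{Runge Approximation and Continuation of Green Operators}\label{sec:Runge}

We return to the operators of Theorem \ref{thm:Green}. Let $\cO_t=B_t(-te_n)$. These balls increase with $t$ and have the origin on their boundary. We first work under the hypothesis
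\begin{itemize}
\item[(H)] $\overline{B_{10}}\subset U$, the coefficients of $L_1,L_2$ are bounded by one in $B_{10}$, and $G_1,G_2$ agree on $\cO_5$.
\end{itemize}
It is preserved by the rescaling $u\mapsto u(\rho\,\cdot)$ with $\rho\leq1$, and by passing from $(L_1,L_2)$ to $(L_2^t,L_1^t)$. In this section the constants $C$ may depend on the Green operators. All exponents and radii in Lemma \ref{lem:transfer} and in Steps 1 and 2 of the proof of Proposition \ref{prop:local} depend only on $n$.

\begin{lem}\label{lem:transfer}
There is $\kappa=\kappa(n)\in(0,\frac14)$ such that under (H) the following holds. For each solution $u\in L^2(B_1)$ of $L_2u=0$ there is a unique solution $\mathcal Tu$ of $L_1v=0$ in $B_\kappa$ which equals $u$ in $B_\kappa\cap\cO_{1/4}$. The map $\mathcal T$ is linear, and $\|\mathcal Tu\|_{L^2(B_\kappa)}\leq C\|u\|_{L^2(B_1)}$.
\end{lem}

\begin{proof}
Uniqueness, and hence linearity, follows from unique continuation. Let $\|u\|_{L^2(B_1)}=1$ and $B'=B_1(-3e_n)\Subset\cO_5$.

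\emph{Step 1: Approximation.} Let $\varphi\in L^2(B_{1/2})$ and $v=G_2^t\varphi$. Let $\chi\in C_c^\infty(B_1)$ equal one on $B_{3/4}$. Then $\int u\varphi=\int v[L_2,\chi]u$. We apply Lemma \ref{lem:three} to $v$ along chains of balls in $B_9\setminus\overline{B_{1/2}}$, and then Young's inequality. This gives exponents $\theta\in(0,1)$ and $N>0$ such that for all $i\geq0$
\[
\Big|\int u\varphi\Big|\leq C\|v\|_{L^2(B_1\setminus B_{3/4})}\leq C\|v\|_{L^2(B')}^\theta\|\varphi\|^{1-\theta}\leq2^{-i}\|\varphi\|+C2^{Ni}\|G_2^t\varphi\|_{L^2(B')}.
\]
By the Hahn--Banach theorem there are $F_i\in L^2(B')$ with
\[
\|u-G_2F_i\|_{L^2(B_{1/2})}\leq2^{-i},\qquad\|F_i\|\leq C2^{Ni}.
\]

\emph{Step 2: Transfer.} The functions $v_i=G_1(F_{i+1}-F_i)$ solve $L_1v_i=0$ in $B_2$, and $\|v_i\|_{L^2(B_2)}\leq C2^{Ni}$. By (H), $\|v_i\|_{L^2(\cO_{1/4})}\leq2^{1-i}$. We use Lemma \ref{lem:three} with centre $-e_n/4$ and radii $\frac14,\frac14+\kappa,1$. For small $\kappa$ its exponent is close to one, so $\|v_i\|_{L^2(B_\kappa)}\leq C2^{-i/2}$. Thus $\mathcal Tu=\lim G_1F_i$ exists in $L^2(B_\kappa)$ and has the stated properties.
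\end{proof}

\begin{prop}\label{prop:local}
There are $\delta,\eta\in(0,1)$, depending only on $n$, with the following property. Assume (H), and let the coefficients be bounded by $\eta$ in $B_{10}$. Then near the origin $L_1=gL_2g^{-1}$, for a nowhere vanishing Lipschitz function $g$ which equals one in $\cO_\delta$.
\end{prop}

\begin{proof}
Let $\delta=\kappa^2\rho_0/(16\rho_1)$, $x_0=-\delta e_n$ and $S=B_1\setminus B_{\kappa^2/8}$. Then $\cO_\delta=B_\delta(x_0)\subset B_{\kappa^2/8}$.

\emph{Step 1: Transfer of singular solutions.} Let $u$ be a square integrable solution of $L_2u=0$ in $B_1\setminus\overline{B_{\delta/2}(x_0)}$. Multiplying it by a fixed cut-off function, we obtain $\tilde u$ which vanishes near $\overline{B_{\delta/2}(x_0)}$ and equals $u$ outside $B_{2\delta/3}(x_0)$. We set
\[
F=L_2\tilde u,\qquad h=\tilde u-G_2F,\qquad v=G_1F+\mathcal Th.
\]
Then $L_1v=F$ in $B_\kappa$, $v=\tilde u$ in $\cO_\delta$ and $\|v\|_{L^2(B_\kappa)}\leq C\|u\|$. We claim that
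\begin{align}\label{eq:far}
\|v\|_{L^2(B_\kappa\setminus B_{\kappa/2})}\leq C\|u\|_{L^2(S)}.
\end{align}
Let $\chi\in C_c^\infty(B_{\kappa^2/2})$ equal one on $B_{\kappa^2/4}$. If $L_2^t\psi=0$ in $B_{\kappa^2/2}$, then testing with $\chi\tilde u$ gives
\[
\Big|\int F\psi\Big|=\Big|\int\psi[L_2,\chi]u\Big|\leq C\|u\|_{L^2(S)}\|\psi\|_{L^2(B_{\kappa^2/2})}.
\]
Let $\varphi\in L^2(B_1\setminus B_{\kappa/2})$. We may take $\psi=G_2^t\varphi$. We may also let $\psi$ be the transfer of $G_1^t\varphi$ which Lemma \ref{lem:transfer} provides for the pair $(L_2^t,L_1^t)$ at scale $\kappa/2$. It equals $G_1^t\varphi$ in $\cO_\delta\supset\supp F$. By duality,
\[
\|G_jF\|_{L^2(B_1\setminus B_{\kappa/2})}\leq C\|u\|_{L^2(S)}\quad\mbox{for }j=1,2.
\]
So $h$ satisfies the same bound. It extends to all of $B_1$, because $\chi'h=G_2[L_2,\chi']h$ for $\chi'\in C_c^\infty(B_1)$ with $\chi'=1$ on $B_{1/2}$. Lemma \ref{lem:transfer} now gives \eqref{eq:far}.

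\emph{Step 2: Kelvin transform.} Let
\[
\iota(x)=x_0+\rho_1\delta\frac x{|x|^2},\qquad\mathcal Ku=|x|^{2-n}u\circ\iota,\qquad\tilde L_j=(\rho_1\delta)^2|x|^{-4}\mathcal KL_j\mathcal K^{-1}.
\]
The inversion $\iota$ maps $\{|x|>\rho_1\}$ onto $\cO_\delta\setminus\{x_0\}$, and $\iota(\rho_1e_n)=0$. By the choice of $\delta$, $\iota^{-1}(S)\subset B_{\rho_0}$. The transformation preserves the Laplacian. Hence $\tilde L_j$ is admissible in $\{\rho_1\delta/3<|x|<3\rho_1\}$, with coefficients bounded by $C(n)\eta$. Let $\chi_1$ be a cut-off function in this annulus which equals one for $\rho_1\delta/2\leq|x|\leq2\rho_1$, and put
\[
\hat L_j=-\D+\chi_1(\tilde L_j+\D).
\]
For small $\eta$ these operators satisfy the assumptions of Section \ref{sec:Gauss}. They coincide for $|x|>\rho_1$, since $L_1=L_2$ in $\cO_5$.

\emph{Step 3: Conclusion.} Let $X$ be the space associated with $\hat L_2$. For $\hat u\in X$ we apply Step 1 to $u=\mathcal K^{-1}\hat u$. With $\chi_2\in C_c^\infty(B_\kappa)$ equal to one on $B_{3\kappa/4}$, we define
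\[
T\hat u=\mathcal K(\chi_2v)\mbox{ in }B_{3\rho_1/2},\qquad T\hat u=\hat u\mbox{ outside }B_{\rho_1}.
\]
The two definitions agree on the overlap, since $v=u$ in $\cO_\delta\setminus B_{2\delta/3}(x_0)$. Condition (i) of Proposition \ref{prop:rigid} follows from Step 1 and Caccioppoli's inequality. Furthermore,
\[
\hat L_1T\hat u=(\rho_1\delta)^2|x|^{-4}\mathcal K([L_1,\chi_2]v),
\]
so (ii) follows from \eqref{eq:far} and $\iota^{-1}(S)\subset B_{\rho_0}$. We apply Proposition \ref{prop:rigid} at the point $\rho_1e_n$ and undo the transformation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Green}]
Fix a ball $U_1\Subset U_0$. Let $W\subset U$ be the open set of points near which there is a nowhere vanishing Lipschitz function $g$ with
\begin{align}\label{eq:matched}
L_1=gL_2g^{-1}\quad\mbox{and}\quad G_1F=gG_2F\mbox{ for all }F\in H_c^{-1}(U_1).
\end{align}
It contains $U_0$, where we can take $g=1$. Let $W_0$ be the component of $W$ which contains $U_0$.

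\emph{Step 1: The function $g$ is unique.} It suffices to show that the functions $G_2F$ in \eqref{eq:matched} cannot all vanish in a small ball $B$. If they did, then for $\varphi\in C_c^\infty(B)$ the function $G_2^t\varphi$ would vanish in $U_1$, and hence in the connected set $U\setminus\overline B$. Thus $\int u\varphi=0$ for every solution of $L_2u=0$ near $\overline B$. This is impossible, because the Dirichlet problem in small balls provides non-trivial solutions. So the local functions $g$ define a single function on $W$.

\emph{Step 2: The operators $g^{-1}G_1g$ and $G_2$ agree on $W_0$.} Let $\varphi\in H^{-1}_c(W_0)$. By \eqref{eq:matched}, both $gG_1^t\varphi$ and $G_2^t(g\varphi)$ solve $L_2^tv=g\varphi$ in $W_0$, and they coincide in $U_1$. Hence they coincide in $W_0$. Transposition gives the claim.

\emph{Step 3: $W_0=U$.} Otherwise there is a ball $B\subset W_0$ with $\overline B\subset U$ and a point $x_*\in\p B\setminus W_0$. By \eqref{eq:drift}, $g^{-1}\nabla g$ is bounded in $B$. Extending $\log g|_B$ to a Lipschitz function, we obtain a nowhere vanishing, locally Lipschitz extension $\hat g$ of $g|_B$ to $U$. By Step 2, the operators $\hat g^{-1}L_1\hat g$ and $L_2$ have Green operators which agree on $B$. After a rigid motion and a sufficiently strong rescaling about $x_*$, Proposition \ref{prop:local} applies to them.

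Thus $L_1=\tilde gL_2\tilde g^{-1}$ in a ball $B'$ about $x_*$, where $\tilde g=g$ in a non-empty open subset of $B'\cap B$. We may assume that $B'\cap U_1=\emptyset$. For $F\in H_c^{-1}(U_1)$ the function $G_1F-\tilde gG_2F$ then solves $L_1v=0$ in $B'$ and vanishes in an open subset. So it vanishes in $B'$. This shows that $x_*\in W_0$, a contradiction.
\end{proof}

\section{Simultaneous Recovery in the Bulk and on the Boundary}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $V_1=V_2$ and $\nabla g=i(A_2-A_1)g$, where $g$ and $g^{-1}$ are Lipschitz. Then
\begin{align}\label{eq:gauge}
\cB_1(gu,g^{-1}v)-\cB_2(u,v)=\int_{\Sigma_1}(q_1-q_2)uv\,dS\quad\mbox{for }u,v\in H^1(\Omega,w).
\end{align}
If also $q_1=q_2$ and $g=1$ on $\Sigma_2$, then $u_1^f=gu_2^f$ and the Dirichlet-to-Neumann maps are equal. We turn to the converse.

\emph{Step 1: The bulk potentials.} Proposition \ref{prop:extension} and Theorem \ref{thm:Green}, with a ball $U_0\subset D$, give $L_1=gL_2g^{-1}$ and $G_1=gG_2g^{-1}$ in $U$. By \eqref{eq:drift}, $\nabla g=i(A_2-A_1)g$. In particular $g=1$ in $D$, and $|g|=1$ if the $A_j$ are real. Since $\nabla\log|g|$ is bounded and $\Omega$ is a Lipschitz domain, $g$ and $g^{-1}$ are Lipschitz on $\overline\Omega$. By \eqref{eq:Lext}, $V_1-V_2=g^{-1}L_1g-L_2=0$.

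\emph{Step 2: The boundary potential.} Let $F\in C_c^\infty(U)$, $u=G_2F$ and $v\in\widetilde\cV$. As $gu=G_1(gF)$, we have
\[
\widetilde\cB_1(gu,g^{-1}v)=\langle F,wv\rangle=\widetilde\cB_2(u,v).
\]
So $\int_{\Sigma_1}(q_1-q_2)uv\,dS=0$ by \eqref{eq:gauge}. The functionals $v\mapsto\langle F,wv\rangle$ separate the points of $\widetilde\cV$, so they are dense in its dual. Hence the functions $G_2F$ are dense in $\widetilde\cV$, and the last identity holds for all $u,v\in\widetilde\cV$. Therefore $q_1=q_2$.

\emph{Step 3: The gauge on $\Sigma_2$.} Let $f$ be a smooth datum on $\Sigma_2$ and $v=u_1^f-gu_2^f$. Since $g=1$ on $\Gamma$, we have $v=0$ on $\Gamma$ and $g^{-1}h-h\in\cV$ for all $h\in C_c^\infty(U)$. By \eqref{eq:gauge},
\[
\cB_1(v,h)=\cB_1(u_1^f,h)-\cB_2(u_2^f,h)=0.
\]
The extension of $v$ by zero thus solves $L_1v=0$ in $U$, and so $v=0$. Hence $f=gf$ on $\Sigma_2$ for all $f$, which gives $g=1$ on $\Sigma_2$.
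\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
\emph{Step 1: Boundary values.} We recall the standard argument showing that $w_1=w_2$ on $\Sigma_2$. Suppose that $w_1-w_2\geq c>0$ in $\Omega\cap B_{2\rho}(p)$, where $p\in\Sigma_2$ and $B_{2\rho}(p)\cap\p\Omega\subset\Sigma_2$. Choose real $f_k\in C_c^\infty(B_\rho(p))$ whose traces are orthonormal in $H^{1/2}(\p\Omega)$. The solutions $u_j=u_j^{f_k}$ tend to zero weakly in $H^1(\Omega)$, and hence strongly in $L^2(\Omega)$ and $L^2(\p\Omega)$. By Caccioppoli's inequality, $\nabla u_1\to0$ in $L^2(\Omega\setminus B_{2\rho}(p))$. Therefore
\[
0=\cB_1(u_1,u_1)-\cB_2(u_2,u_2)=(\cB_1-\cB_2)(u_1,u_1)+\cB_2(u_1-u_2,u_1-u_2)\geq c\|\nabla u_1\|^2-o(1).
\]
So $u_1\to0$ in $H^1(\Omega)$, which contradicts the normalization of $f_k$. The case $w_1<w_2$ is symmetric.

\emph{Step 2: Conclusion.} Proposition \ref{prop:extension} and Theorem \ref{thm:Green} now give $L_1=gL_2g^{-1}$ in $U$, with $g=1$ in a ball in $D$. Both operators annihilate constants. Hence $L_1(g-1)=gL_21=0$, and $g=1$ by unique continuation. By \eqref{eq:drift}, $\nabla\log w_1=\nabla\log w_2$, so $w_1=w_2$. Theorem \ref{thm:main} then yields $q_1=q_2$.
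\end{proof}

\begin{rmk}\label{rmk:degenerate}
Let $\Omega$ be smooth and let $w=d^{1-2s}$ near $\p\Omega$, with $s\in(0,1)$. Instead of (W2), assume that $A_j$ and $V_j$ vanish in $O=\Omega\cap B_\rho(p)$ for one point $p\in\Sigma_2$ and a small $\rho$. A solution of $\nabla\cdot w\nabla v=0$ in $O$ whose Dirichlet and weighted Neumann data vanish near $p$ is zero; see the proof of \cite[Proposition 5.1]{CR21} and the references there. If the Dirichlet-to-Neumann maps are equal, the solutions $v_j^h$ of the two transposed problems with datum $h$ therefore coincide in $O$.

Let $G_j$ be defined as in Proposition \ref{prop:extension}, but with $\cB_j$ and $\cV$. The Neumann datum of $G_jF$ is $h\mapsto-\langle F,wv_j^h\rangle$. A second use of boundary unique continuation shows that $G_1,G_2$ agree on $O$. Steps 1 and 2 of the proof of Theorem \ref{thm:main}, with $U=\Omega$, then give $V_1=V_2$, $q_1=q_2$ and the gauge equivalence of $A_1$ and $A_2$.
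\end{rmk}

\begin{thebibliography}{CFKU26}

\bibitem[AU04]{AU04} H.~Ammari and G.~Uhlmann. Reconstruction of the potential from partial Cauchy data for the Schr\"odinger equation. \emph{Indiana Univ. Math. J.} 53, 2004.

\bibitem[B09]{B09} B.~Berndtsson. Curvature of vector bundles associated to holomorphic fibrations. \emph{Ann. of Math.} 169, 2009.

\bibitem[CaR16]{CaR16} P.~Caro and K.~M. Rogers. Global uniqueness for the Calder\'on problem with Lipschitz conductivities. \emph{Forum Math. Pi} 4, 2016.

\bibitem[CFKU26]{CFKU26} C.~I. C\^arstea, A.~Feizmohammadi, K.~Krupchyk and G.~Uhlmann. The anisotropic Calder\'on problem and its linearizations from local boundary measurements. arXiv:2612.32591.

\bibitem[CR21]{CR21} G.~Covi and A.~R\"uland. On some partial data Calder\'on type problems with mixed boundary conditions. \emph{J. Differential Equations} 288, 2021. Numbering as in arXiv:2006.03252.

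\bibitem[DKSU09]{DKSU09} D.~Dos Santos Ferreira, C.~E. Kenig, J.~Sj\"ostrand and G.~Uhlmann. On the linearized local Calder\'on problem. \emph{Math. Res. Lett.} 16, 2009.

\bibitem[FK26]{FK26} A.~Feizmohammadi and K.~Krupchyk. Complex geometric optics and the local Calder\'on problem. arXiv:2612.48908.

\bibitem[Ha26]{H26} B.~Harrach. The planar Calder\'on problem with local boundary measurements. arXiv:2612.41631.

\bibitem[H63]{H63} L.~H\"ormander. \emph{Linear Partial Differential Operators}. Springer, 1963.

\bibitem[IUY12]{IUY12} O.~Imanuvilov, G.~Uhlmann and M.~Yamamoto. Partial Cauchy data for general second order elliptic operators in two dimensions. \emph{Publ. Res. Inst. Math. Sci.} 48, 2012.

\bibitem[I07]{I07} V.~Isakov. On uniqueness in the inverse conductivity problem with local data. \emph{Inverse Probl. Imaging} 1, 2007.

\bibitem[KSU07]{KSU07} C.~E. Kenig, J.~Sj\"ostrand and G.~Uhlmann. The Calder\'on problem with partial data. \emph{Ann. of Math.} 165, 2007.

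\bibitem[KU14]{KU14} K.~Krupchyk and G.~Uhlmann. Uniqueness in an inverse boundary problem for a magnetic Schr\"odinger operator with a bounded magnetic potential. \emph{Comm. Math. Phys.} 327, 2014.

\bibitem[LLS20]{LLS20} M.~Lassas, T.~Liimatainen and M.~Salo. The Poisson embedding approach to the Calder\'on problem. \emph{Math. Ann.} 377, 2020.

\bibitem[O26]{O26} OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch. Preprint, github.com/openai/math, September 2026.

\bibitem[PS23]{PS23} G.~P. Paternain and M.~Salo. Carleman estimates for geodesic X-ray transforms. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 56, 2023.

\bibitem[RS19]{RS19} A.~R\"uland and M.~Salo. Quantitative Runge approximation and inverse problems. \emph{Int. Math. Res. Not.}, 2019.

\end{thebibliography}

\end{document}
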